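# On the Picard groups of double Hurwitz spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of genus $g$ covers of the line with arbitrary prescribed ramification over two points, and simple branching elsewhere, has trivial rational Picard group once $g$ exceeds an absolute constant. The constant depends neither on the degree nor on the ramification. Some bound on $g$ is necessary, since in genus one these spaces include the modular curves $Y_1(d)$. It follows also that compactified double ramification loci of large genus carry no holomorphic one-forms or two-forms.

## 1. Introduction

The Picard rank conjecture [DE; HM, Conjecture 2.49] asserts that the Hurwitz space of simply branched covers of $\mathbb P^1$, of degree $d$ and genus $g$, has trivial rational Picard group. It was proved for $d\le5$ by Deopurkar and Patel [DP], for $d\ge g$ by Mullane [Mu], and for $g$ large in terms of $d$ by Landesman and Levy [LL1], whose bound was improved by Ma [Ma]. The simply branched case is also the subject of a recent preprint of Wen [We]. We do not use that preprint, and we claim nothing new for that case.

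It is natural to ask the same question when arbitrary ramification profiles $\mu$ and $\nu$ are prescribed over $0$ and $\infty$. Write $a=(\mu,-\nu)\in\mathbb Z^\ell$, and consider the *double ramification locus*
$$DR_g(a)=\Big\{(C,p_1,\dots,p_\ell):\ \sum a_ip_i=\operatorname{div}f\text{ for some }f\Big\}\subset M_{g,\ell}.$$
The *double Hurwitz space* $H_g(\mu,\nu)$ is the open part on which $f$ is simply branched over $\mathbb C^*$. The results of [LL2] imply that its rational Picard group vanishes when $g$ is large in terms of $d$. We know of no earlier result that holds for all profiles in a fixed genus $g\geq 2$.

In a fixed genus the problem differs from the classical one. Simple Hurwitz spaces become easy as $d$ grows, because of Riemann–Roch. The spaces $H_g((d),(d))$, by contrast, have dimension $2g-1$ for every $d$. They parametrize curves with two points whose difference is $d$-torsion. For $g=1$ their components are open in modular curves, whose Picard groups contain Jacobians of unbounded dimension.

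We shall prove that this behaviour stops. *There is an absolute constant $g_0$ such that $\operatorname{Pic}H_g(\mu,\nu)\otimes\mathbb Q=0$ for all $g\ge g_0$ and all $d$, $\mu$, $\nu$.* More precisely, a smooth compactification has no first rational cohomology, and its second rational cohomology is spanned by boundary divisors (Theorem 4.8). We have not computed $g_0$.

The proof proceeds by gluing covers along circles. When $f$ has many zeros and poles compared with its genus, the Abel–Jacobi map is close to being a fibration, and the low-degree homology of its fibre can be computed. We show that in large genus and degree, every low-degree class is a sum of classes obtained by gluing from this case.

Section 2 sets up the gluing and classifies connected components. Section 3 treats covers with many zeros and poles. Section 4 carries out the reduction and ends with the main theorem.

## 2. Background

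All homology has rational coefficients. An *absolute* constant is one that does not depend on the degree or the ramification.

### 2.1. Framed covers

Let $A$ be the closed annulus with interior $\mathbb C^*$. The two ends of the positive real axis give a base point on each boundary circle.

**Definition 2.1.** Let $\sigma,\tau\in S_d$. A *framed cover* from $\sigma$ to $\tau$ is a degree $d$ branched cover $\Sigma\to A$, unbranched over $\partial A$, together with numberings of the two base fibres in which the inner and outer monodromies are $\sigma$ and $\tau$. We write $\mathcal D_g=\mathcal D_g(\sigma,\tau)$ for the space of connected framed covers of genus $g$, and $\mathcal X_g\subset\mathcal D_g$ for the subspace of simply branched ones.

Let $\ell$ be the total number of cycles of $\sigma$ and $\tau$, and put $n=2g-2+\ell$. Then $\mathcal X_g$ is a finite covering space of the unordered configuration space $\operatorname{Conf}_n(\mathbb C^*)$.

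Algebraically, a point of $\mathcal D_g$ consists of a point of $DR_g(a)$, a function $f$ with divisor $\sum a_ip_i$, and a tangent direction at each $p_i$ along which $f$ is positive. Since $DR_g(a)$ is smooth of dimension $n-1$, the variety $\mathcal D_g$ is smooth of dimension $n$. The branch map to $\operatorname{Sym}^n\mathbb C^*$ is quasi-finite. Hence $\mathcal D_g\setminus\mathcal X_g$ is a divisor, and at its general points exactly two branch points collide. If $X$ is a component of $\mathcal X_g$, we denote by $D$ the component of $\mathcal D_g$ containing it.

The numberings allow us to glue a cover $y$ to the outside of a cover $x$ when the monodromies match. (For this way of rigidifying covers, see [JKK, Pe].) We write $xy$ for the result. For a fixed simply branched $y$, the map $x\mapsto xy$ is continuous on all of $\mathcal D_g$. Indeed, $\mathcal D_g$ is open in the normalization of $\operatorname{Sym}^n\mathbb C^*$ in $\mathcal X_g$, and this normalization is topologically the Fox completion of the covering.

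For a transposition $t$, let $xt$ be obtained from $x$ by adding a branch point with monodromy $t$ next to the outer base point. We call $U_t=tt$ a *handle*. A handle lies in a disc with trivial boundary monodromy, so it can be dragged along any path without affecting the rest of the cover. Consequently handles commute up to homotopy with each other and with the addition of branch points. For the same reason, $t$ can be replaced by any conjugate under the monodromy group of the rest of the cover without leaving the component.

### 2.2. Components

Consider a connected, simply branched framed cover. Its local monodromies generate a normal subgroup of the monodromy group. Being generated by transpositions, this subgroup is the product of the symmetric groups on its orbits, which we call *blocks*. The boundary monodromy permutes the blocks cyclically.

**Definition 2.2.** The *type* of the cover consists of the partitions of the two base fibres into blocks, and the bijection between the two sets of blocks given by transport along the real axis. Let $e$ be the number of blocks. The cover is *primitive* if $e=1$. A handle $U_t$ is *internal* if $t$ is supported in one block.

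An internal handle preserves the type, and any other handle decreases $e$. A cover with $e$ blocks factors through $z\mapsto z^e$. This identifies the covers of a given type with a Zariski open set of primitive covers of degree $d/e$, namely those whose branch points have distinct $e$-th powers.

The following is a framed version, in genus at least two, of a theorem of Wajnryb [Wa].

**Proposition 2.3.** *Let $g\ge2$. For each type with $e<d$, the covers of that type form exactly one component $X_g$ of $\mathcal X_g(\sigma,\tau)$.*

*Proof.* We may assume $e=1$. To *rotate* a boundary circle is to change its numbering by a power of the corresponding cycle. A handle joining two sheets of a circle of degree $m$ has a *length* in $\mathbb Z/m$, defined up to sign.

A handle of length one absorbs rotations on either side. Indeed, it consists of two pairs of pants meeting in circles of degrees $1$ and $m-1$. Dragging one of its branch points $m-1$ times around $A$ leaves these circles unchanged, and rotates the adjacent circle of degree $m$ by one step.

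Let $x$ be primitive. If $\sigma$ has several cycles, some branch cycle joins two of them. Hurwitz moves bring it to the innermost position, and the remaining cover is still connected. Repeating this at both ends, we deform $x$ to $\alpha x'\beta$, where $\alpha,\beta$ have genus zero and $x'$ goes from a $d$-cycle to a $d$-cycle. Apply the same argument after the first branch point of $x'$, and continue. This splits $x'$ into $g$ covers of genus one between $d$-cycles.

Up to rotation and scaling, such genus one covers are parametrized by open subsets of the connected curves $Y_1(N)$, $1<N\mid d$. So up to rotation each deforms to a handle, and a handle of length $b$ deforms to one of length $b'$ whenever $\gcd(b,d)=\gcd(b',d)$.

Suppose the first handle has length $b$, and the rest of the cover has $e'$ blocks. Then $\gcd(b,e')=1$. By dragging the handle we may change $b$ by multiples of $e'$, so we can make it a unit modulo $d$, and then equal to $1$. Now each of the other handles has primitive complement, and can be given length one as well.

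The covers $\alpha,\beta$ vary in irreducible families of polynomials $c\prod(z-z_i)^{|a_i|}$, and rotations of the intermediate circles are absorbed by the handles. Hence primitive covers exist, and the abelian group of rotations of the boundary circles acts transitively on their components. Each generator of this group fixes some component: add a handle of length one, on the relevant circle, to a primitive cover of genus $g-1$. So the action is trivial. ∎

**Remark 2.4.** It follows that for $g\ge3$ and any internal $U_t$, every point of $X_g$ can be deformed into $X_{g-1}U_t$. The same holds at the inner boundary. For a disconnected cover we may apply this to each component separately.

### 2.3. Fixed degree

**Theorem 2.5** (Landesman–Levy). *Fix $d\ge2$ and $k$. For $n$ sufficiently large, the branch map induces an isomorphism on $H_k$*

1. *from each component of the space of connected, simply branched degree $d$ covers of a disc, with one numbered fibre, to $\operatorname{Conf}_n(\mathbb C)$;*
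2. *from the primitive component of $\mathcal X_g(\sigma,\tau)$ to $\operatorname{Conf}_n(\mathbb C^*)$.*

Both are cases of [LL2, Theorem 1.4.6]. That theorem concerns a finite rack $c$ with components $c_1,\dots,c_v$. It says that if sufficiently many branch points lie in $c_1$, each component of the Hurwitz space of generating tuples has the same $H_k$ as its image in the Hurwitz space of $c/c_1$.

For (1), take $c=c_1$ to be the set of transpositions. For (2), add a component $c_2=S_d$, with exactly one branch point, to record the inner numbering. Here $S_d$ acts on $c_2$ by right multiplication, and $h\in c_2$ acts as $h^{-1}\sigma h$. Then $c/c_1$ is the trivial rack with two elements, and the corresponding Hurwitz space is homotopy equivalent to $\operatorname{Conf}_n(\mathbb C^*)$.

## 3. Covers with many boundary circles

### 3.1. Surfaces mapping to a circle

Let $\Sigma_g$ be a connected oriented surface of genus $g$ with nonempty boundary, and fix a map $\partial\Sigma_g\to S^1$ of total degree zero. Consider the homotopy quotient
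$$\mathcal S_g=\operatorname{Map}_\partial(\Sigma_g,S^1)/\!\!/\operatorname{Diff}_\partial(\Sigma_g).$$

**Proposition 3.1.** *There is a constant $g_*\ge3$, independent of the boundary data, such that for $g\ge g_*$ each component of $\mathcal S_g$ has $\dim H^1=1$ and $H^2=\mathbb Q\kappa_1$.*

*Proof.* The components of the mapping space are contractible. Thus $\mathcal S_g\simeq\Phi_g/\!\!/\Gamma_g$, where $\Phi_g$ is the set of components and $\Gamma_g$ is the mapping class group. We may assume that the boundary map is constant on an interval. Attaching a one-holed torus there gives $\Phi_{g+1}=\Phi_g\times\mathbb Z^2$.

Let $V\colon\mathcal S_g\to\mathcal S_{g+1}$ attach a torus carrying the constant map. Put $R_k(g)=H_k(\mathcal S_{g+1},\mathcal S_g)$. We show by induction on $k$ that $R_k(g)=0$ for $g$ large in terms of $k$ alone.

The semi-simplicial set of tethered tori has $p$-simplices $\Gamma_g/\Gamma_{g-p-1}$ and is $\frac{g-3}2$-connected [HV; RWW, §5.6]. Attach the tethers to a part of the interval not used by $V$. We obtain a spectral sequence
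$$E^1_{p,q}=\bigoplus_{(\mathbb Z^2)^{p+1}}R_q(g-p-1),\qquad p\ge-1,$$
converging to zero for $p+q\le\frac{g-3}2$. By induction, $\bigoplus_{\mathbb Z^2}R_k(g-1)\to R_k(g)$ is onto for large $g$.

Iterating three times, $R_k(g)$ is spanned by the images of maps that attach a genus three surface carrying a class in $\mathbb Z^6$. Such a map depends only on the $\mathrm{Sp}_6(\mathbb Z)$-orbit of the class. We may therefore assume that the class vanishes on two of the three tori. Attaching one of these is homotopic to $V$, so it induces zero on $\ker V_*$ and on $\operatorname{coker}V_*$. Attaching both induces zero on $R_k$, which completes the induction.

It remains to find the stable homology. On a given component, replace $S^1$ by a finite cover so that the maps become surjective on $\pi_1$. (We only use boundary data of nonzero degree on some circle, so this is possible; we include this assumption in the statement.) By [GRW, Theorem 1.5], the stabilization of the space of $\pi_1$-surjective $\theta$-structures has the homology of $\Omega^\infty MT\theta$. We apply this to $\theta\colon BSO(2)\times S^1\to BO(2)$. The rational cohomology of a component of $\Omega^\infty MT\theta$ is free graded commutative on the classes $\kappa_i$ of degree $2i$ and on one class of degree $2i-1$, for each $i\ge1$. ∎

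### 3.2. The Abel–Jacobi map

Sending a cover $f$ to $f/|f|$ defines a map $\mathcal D_g\to\mathcal S_g$, where the boundary circles have degrees $a_i\neq0$.

**Proposition 3.2.** *If $g\ge2$ and $\ell\ge4g+8$, this map is an isomorphism on $H_k$ for $k\le2$.*

*Proof.* Let $\mathcal C$ and $\mathcal J$ be the universal curve and Jacobian over $M_g$, and let $\mathbb V$ be the Lie algebra bundle of $\mathcal J$. Using the map $\sum a_ip_i$ and the exponential, form
$$\overline Y=\mathcal C^\ell\times_{\mathcal J}\mathbb V.$$
This is proper over $\mathbb V$. Let $Y\subset\overline Y$ be the locus of distinct points, with projection $\pi\colon Y\to\mathbb V$. The preimage of the zero section is $DR_g(a)$. We first show that
$$H_k(DR_g(a);\mathcal L)\xrightarrow{\ \sim\ }H_k(Y;\mathcal L)\qquad\text{for }k<\ell/2-2g,\tag{1}$$
for any local system $\mathcal L$ of finite rank on $Y$. The argument is a vanishing cycle estimate of the kind used in [Ka].

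Stratify $\overline Y$ according to which points coincide, and call the sum of the $a_i$ in a cluster its weight. A nonzero holomorphic differential has at most $2g-2$ zeros. So a stratum with at least $2g-1$ clusters of nonzero weight maps submersively to $\mathbb V$, and near it the pair $(\overline Y,Y)$ is locally a product over $\mathbb V$. In particular, $\pi$ is smooth of relative dimension $N=\ell-g$. A cluster of weight zero has at least two points. Hence the remaining strata meet each fibre in dimension at most $\delta=\ell/2+g-1$.

Pull back to a holomorphic disc in $\mathbb V$, and consider the vanishing cycles of $\mathcal L$ extended by zero. By right $t$-exactness and the preceding paragraph, their $j$-th cohomology sheaf has support of dimension at most $\min(\delta,N-j)$. Their hypercohomology thus vanishes above degree $N+\delta$. It follows that the constructible sheaf $R^i\pi_!\mathcal L$ is locally constant for $i>N+\delta+1$.

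Put $K=R\pi_!\mathcal L$. The Gysin map
$$H_c^{i-2g}(M_g,K|_{M_g})\to H_c^i(\mathbb V,K)$$
is an isomorphism for complexes with locally constant cohomology. The truncation $\tau_{\le N+\delta+1}K$ contributes to neither side when $i>N+\delta+1+2\dim\mathbb V$. Poincaré duality now gives (1), since $N-\delta-1=\ell/2-2g$.

A point of $Y$ is a pointed curve with a class in $H_1(C,\{p_i\};\mathbb Z)$ of boundary $\sum a_ip_i$. Equivalently, it is a pointed curve with a homotopy class of maps $C\setminus\{p_i\}\to S^1$ having winding numbers $a_i$. Each class contains a circle of harmonic maps $\exp(i\operatorname{Im}\int\omega)$, where $\omega$ is a differential with simple poles.

Let $\mathcal E$ parametrize a point of $Y$, such a harmonic map, and a tangent direction at each $p_i$ along which the map tends to $1$. This is a principal circle bundle over a finite cover of $Y$. Its restriction to $DR_g(a)$ is $\mathcal D_g/\mathbb R_{>0}$. Since (1) holds for $k\le3$, the Gysin sequence shows that $\mathcal D_g\to\mathcal E$ is an isomorphism on $H_k$ for $k\le2$.

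Finally, $\mathcal E\simeq\mathcal S_g$. Indeed, we get a model for $\mathcal S_g$ by allowing all maps on the real blow-up of $C$ that are linear on each boundary circle. In a given homotopy class these retract linearly onto the harmonic ones. ∎

**Definition 3.3.** A component of $\mathcal X_g(\sigma,\tau)$ is *wide* if $g\ge g_*$ and $\ell\ge4g+8$.

**Proposition 3.4.** *If $X$ is wide, then $\dim H_1(D)=1$ and $H_2(X)\to H_2(D)$ is zero.*

*Proof.* By Propositions 3.1 and 3.2, it suffices to show that $\kappa_1$ vanishes on $X$. On the universal curve over $X$, the form $df/f$ identifies $\omega(\sum p_i)$ with $\mathcal O(R)$, where the ramification divisor $R$ over $\mathbb C^*$ is étale over $X$. The normal bundle of $R$ is then both $\omega|_R$ and its dual. So it is torsion, and $\kappa_1$, the pushforward of $R^2$, is zero. ∎

## 4. Covers of large genus

### 4.1. Removing branch points

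Let $x$ be a simply branched framed cover with $n$ branch points, not necessarily connected. Fix a nonempty finite set of points on the outer boundary of $A$. Let $\mathcal A$ be the complex of isotopy classes of systems of arcs from these points to distinct branch points, disjoint away from the boundary. It is $(n-2)$-connected [HW, Proposition 7.2].

Cutting $A$ along a simplex $\rho$ gives a cover $x_\rho$ of a smaller annulus. The surface $x$ is recovered from $x_\rho$ by attaching one band for each arc. Let $N(x)\subset\mathcal A$ consist of those $\rho$ for which $x_\rho$ and $x$ have equally many components. Let $r(x)\geq 0$ be the number of inner circles of $x$ minus its number of components.

**Proposition 4.1.** *The complex $N(x)$ is $(n-r(x)-2)$-connected. In particular, it is $(2g-2)$-connected if $x$ is connected of genus $g$.*

*Proof.* We use induction on $n$ and the bad simplex argument of [HV, Corollary 2.2]. Call $\rho$ *bad* if each of its bands joins two different components of $x_\rho$. In any simplex, the arcs whose bands join different components form the largest bad face. So a join of bad faces is bad, and $N(x)$ consists of the simplices with no bad face.

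Let $\rho$ be a bad $p$-simplex. The simplices in its link that create no further bad faces form the complex $N(x_\rho)$. Here $x_\rho$ has $n-p-1$ branch points, and $r(x_\rho)\le r(x)-1$. By induction this complex is $(n-r(x)-2-p)$-connected, which is the hypothesis of the cited corollary. ∎

Following [EVW], we use the sum of all handles,
$$U=\sum_tU_t\colon H_k(\mathcal X_g(\sigma,\tau))\to H_k(\mathcal X_{g+1}(\sigma,\tau)).$$
Say that $H_k$ is *uniformly stable* if $U$ is an isomorphism whenever $g$ exceeds an absolute constant.

The map $U$ is triangular with respect to the number of blocks, and its diagonal part is the sum of the internal handles. So Proposition 2.3 shows that $H_0$ is uniformly stable.

**Proposition 4.2.** *Suppose that $H_j$ is uniformly stable for all $j<k$. There is an absolute constant $h$ such that for $g>h$, the space $H_k(\mathcal X_g(\sigma,\tau))$ is spanned by classes $zt$. Here $t$ is a transposition and $z$ is a class on a space of connected covers with one branch point fewer.*

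*Proof.* Let the arcs start at a single point, different from the outer base point. Their order at that point makes $N(x)$ a semi-simplicial set. The braid group of $A$ acts on $\coprod_xN(x)$, where $x$ runs over a fibre of $\mathcal X_{g-1}\to\operatorname{Conf}(\mathbb C^*)$. It is transitive on the $p$-simplices of $\mathcal A$, with stabilizer the braid group on $p+1$ fewer points. Hence the homotopy quotient of the set of $p$-simplices is a union of spaces of connected covers with $p+1$ fewer branch points, indexed by $(p+1)$-tuples of transpositions.

Each $U_t$, performed at the base point and away from the arcs, maps this augmented semi-simplicial space to the corresponding one for $\mathcal X_g$. Add these maps on chains, and take the mapping cone. The resulting spectral sequence has
$$E^1_{p,q}=\bigoplus_{(t_0,\dots,t_p)}H_q(\operatorname{cone}U),\qquad p\ge-1.$$
Each summand is the cone of $U$ on a space of connected covers of genus at least $g-p-2$. By Proposition 4.1, the spectral sequence converges to zero for $p+q\le2g-4$.

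For large $g$, the hypothesis gives $E^1_{p,k-p}=0$ for $p\ge1$. It also identifies $E^1_{0,k}$ and $E^1_{-1,k}$ with cokernels of $U$ on $H_k$. Thus $d^1\colon E^1_{0,k}\to E^1_{-1,k}$ is onto. So $H_k(\mathcal X_g)$ is spanned by classes $zt$ and by the image of $U$, which itself consists of sums of such classes. ∎

### 4.2. Moving handles

Two internal handles need not induce the same map on homology. Their difference is however nilpotent, of an order independent of $d$. This is a form of representation stability for configuration spaces; compare [Ch].

**Proposition 4.3.** *Fix a type. Let $P$ be the polynomial ring on the internal handles, acting on $\bigoplus_{g\ge2}H_k(X_g)$. If $v,w\in P$ are monomials with $\deg w\ge(2k+1)\deg v$, then $zw\in zvP$ for every $z\in H_k(X_g)$.*

*Proof.* Let $J$ be the ideal generated by the differences $U_t-U_{t'}$. Write $w=w_0w_1\cdots w_{2k+1}$, with $\deg w_i=\deg v$ for $i\geq1$. Then $\prod_{i\geq1}(w_i-v)\in J^{2k+1}$. So it suffices to show that $J^{2k+1}$ kills $z$.

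Consider in general a bundle $S\to Z$ of connected open surfaces, and a finite cover $W\to S$ with connected fibres over $Z$. For $I\subset\{1,\dots,m\}$, let $E_I$ be the space of $I$-tuples in a fibre of $W\to Z$ with distinct images in $S$. Given a local system $\mathcal L$ on $Z$, let $T_m$ be the total homotopy fibre of the cube of forgetful maps $I\mapsto C_*(E_I;\mathcal L)$. We claim that
$$H_k(T_m)=0\qquad\text{for }2k<m.\tag{2}$$

This is clear for $m=0$. In general, the fibres of $E_{I\cup\{m\}}\to E_I$ are connected open surfaces. Let $\mathcal H_I$ be the local system of their first homology groups. Then $T_m$ is the total fibre of the $(m-1)$-cube $C_*(E_I;\mathcal L\otimes\mathcal H_I)$, shifted up by one. There is a natural exact sequence
$$0\to\bigoplus_{i\in I}\mathcal K_i\to\mathcal H_I\to\mathcal H_\emptyset\to0.$$
Here $\mathcal K_i$ is spanned by loops around the punctures over the $i$-th point, and is pulled back from $E_{\{i\}}$. The quotient contributes a complex of the form $T_{m-1}$ over $Z$. Each $\mathcal K_i$ contributes one of the form $T_{m-2}$ over $E_{\{i\}}$. So (2) follows by induction.

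Now take $Z=X_g$ and $m=2k+1$. Let $S$ be the complement of the branch points in $\mathbb C^*$. Let $W$ parametrize a point of $S$ with a pair of sheets in one block; its fibres are connected because the monodromy group is transitive on such pairs. Inserting small handles defines a map $E_{\{1,\dots,m\}}\to X_{g+m}$.

Push the branch points away from the outer boundary, and fix $m$ points next to the base point. Labelling the $i$-th of them by $t_i$ or $t_i'$ gives $2^m$ sections of $E_{\{1,\dots,m\}}\to X_g$. Apply their alternating sum to a cycle representing $z$. The result is killed, as a chain, by every forgetful map. It therefore lifts to $T_m$, and is a boundary by (2). Its image in $X_{g+m}$ represents $z\prod(U_{t_i}-U_{t'_i})$. ∎

### 4.3. Reduction to wide components

**Proposition 4.4.** *Suppose that $H_j$ is uniformly stable for all $j<k$. There are absolute constants $d_k,g_k$ with the following property. If $X$ is primitive, of degree $d\ge d_k$ and genus $g\ge g_k$, then $H_k(X)$ is spanned by the images of gluing maps $X'\to X$, $x\mapsto xy$, with $X'$ wide.*

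*Proof.* Take $h\ge g_*$ as in Proposition 4.2. Put
$$\Lambda=4h+8,\qquad d_k=4(h+3\Lambda)+8,\qquad g_k=h+3\Lambda+(2k+1)d_k.$$
Removing a branch point lowers the genus by at most one. By iterating Proposition 4.2, we find that $H_k(X)$ is spanned by classes $zy$, where $z\in H_k(X')$ and $X'$ has genus exactly $h$.

Suppose $X'$ is not wide. Then $y$ has fewer than $\Lambda$ inner circles, and hence fewer than $\Lambda$ components. By Remark 2.4 we can deform $y$ to $y_0w$, where each component of $y_0$ has genus at most two and $w$ is a product of handles internal to these components. These handles do not affect the type. So $z'=zy_0$ lies on the primitive component of some genus $h'$, with $h\le h'\le h+3\Lambda$.

Choose transpositions $t_1,\dots,t_s$, with $s\le d_k$, each of which splits a cycle, such that $\tau t_1\cdots t_s$ has at least $d_k$ cycles. Splitting does not change the genus, so $z't_1\cdots t_s$ lies on a wide component. Put $v=U_{t_1}\cdots U_{t_s}$. Since handles commute with the addition of branch points,
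$$z'v=(z't_1\cdots t_s)\,t_s\cdots t_1.$$
Finally, $\deg w=g-h'\ge(2k+1)s$. So $zy=z'w\in z'vP$ by Proposition 4.3. ∎

### 4.4. The first homology

Call a loop in $X$ *local* if it rotates two branch points around each other inside a disc, keeping the others fixed. Let $L\subset H_1(X)$ be the span of the local loops. The meridians of $D\setminus X$ are local, so $H_1(X)/L$ is a quotient of $H_1(D)$.

**Proposition 4.5.** *If $g$ exceeds an absolute constant and $X=X_g$ has $e$ blocks, then $\dim L\le1+\lfloor e/2\rfloor$.*

*Proof.* Consider the following *standard* loops. The first is the half twist of the two branch points of an internal handle, added to a fixed point of $X_{g-1}$. The second moves one internal handle around another that lies in a different block, both being added to a fixed point of $X_{g-2}$.

By Proposition 2.3, the classes of these loops depend only on the transpositions involved. By dragging, they depend only on their orbit under the monodromy group. This leaves one class of the first kind and at most $\lfloor e/2\rfloor$ of the second. We show that they span $L$.

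After an isotopy, a local loop $\gamma$ rotates the last two branch points of a cover $x_0tt'$. The cover $x_0$ has at most three components, and one of them has genus at least $(g-2)/3$. By Remark 2.4, $\gamma=\gamma'w$, where $\gamma'$ is the same rotation on a cover $x_1tt'$ of the same type, and $w$ is a monomial whose degree tends to infinity with $g$. By Proposition 4.3, it suffices to find a monomial $v$ of bounded degree such that $\gamma'v$ is a combination of standard loops.

If $t$ and $t'$ lie in different blocks, take $v=U_tU_{t'}$. Then $\gamma'v$ comes from the configuration space of a disc with three points of each of two colours. Its first homology is spanned by standard loops.

Otherwise, let $Q$ be the union of the supports of $t$ and $t'$, so that $|Q|\le4$. Let $v$ be a large fixed power of the product of all handles supported in $Q$. Then $\gamma'v$ comes from a space of connected covers of a disc of degree $|Q|$. By Theorem 2.5(1), the first homology of that space is spanned by the half twist of a handle. ∎

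**Proposition 4.6.** *If $g$ exceeds an absolute constant, then $\dim H_1(X)/L\le1$.*

*Proof.* A component with $e$ blocks is obtained from a primitive one of degree $d/e$ by removing divisors whose meridians are local. So we may assume that $X$ is primitive. In bounded degree the claim follows from Theorem 2.5(2), since $H_1(\operatorname{Conf}_n\mathbb C^*)$ has dimension two and $L\neq0$. We may therefore apply Proposition 4.4 with $k=1$.

For a transposition $t$ of the inner fibre, glue $U_t$ to the inside of a point of $X_{g-1}$, and drag the handle $d!$ times around $A$. Since $X_{g-1}$ is connected, this gives a well-defined class $\theta_t\in H_1(X)$.

Let $X'\to X$ be a gluing map with $X'$ wide. The same construction gives a loop in $X'$ for each $t$ internal to $X'$, and its image is $\theta_t$. This loop is nonzero modulo $L$, as the product of the branch points has nonzero winding number along it. By Proposition 3.4, it spans $H_1(X')/L$. Hence the $\theta_t$ span $H_1(X)/L$.

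There is also a primitive wide $X'$ that maps to $X$: start from $X_{g_*}$ and split cycles as in the proof of Proposition 4.4. Every $t$ is internal to this $X'$. So all the $\theta_t$ lie on one line modulo $L$. ∎

**Proposition 4.7.** *If $g$ exceeds an absolute constant, then $\dim H_1(X)=2+\lfloor e/2\rfloor$, and $H^1(X)$ is spanned by classes of invertible functions. Moreover, $H_1$ is uniformly stable.*

*Proof.* Let $u_1,\dots,u_n\in\mathbb C^*$ be the critical values of $f^{1/e}$. Consider the functions
$$\prod_iu_i\qquad\text{and}\qquad\prod_{i\ne j}(u_i-\zeta u_j),$$
where $\zeta$ runs over the $e$-th roots of unity up to inversion. They cut out distinct irreducible divisors in $\operatorname{Sym}^n\mathbb C$, and $X$ is a finite cover of the complement. Their winding numbers therefore define a surjection $H_1(X)\to\mathbb Q^{2+\lfloor e/2\rfloor}$. It is bijective by Propositions 4.5 and 4.6.

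Internal handles preserve these winding numbers. So the diagonal part of $U$ is a positive multiple of the identity on each type, and $U$ is an isomorphism. ∎

### 4.5. The Picard group

Let $\overline H$ be a smooth proper Deligne–Mumford compactification of $H=H_g(\mu,\nu)$. One can be constructed from admissible covers [ACV].

**Theorem 4.8.** *There is a constant $g_0$ such that the following holds for all $g\ge g_0$, all $d\geq2$, and all partitions $\mu,\nu$ of $d$.*

1. *We have $H^1(\overline H)=0$, and $H^2(\overline H)$ is spanned by the boundary divisors.*
2. *We have $\operatorname{Pic}H_g(\mu,\nu)\otimes\mathbb Q=0$.*
3. *On the primitive component, the classes of the boundary divisors satisfy exactly one linear relation.*

*Proof.* We first show that $W_1H^1(X)=W_2H^2(X)=0$ for every component $X$ of $\mathcal X_g(\sigma,\tau)$. The first vanishing follows from Proposition 4.7. The group $W_2H^2(X)$ is the image of the cohomology of any smooth compactification, so its vanishing passes to open subsets. We may thus assume that $X$ is primitive.

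As $H_0$ and $H_1$ are uniformly stable, Proposition 4.4 applies with $k=2$. Suppose $d\ge d_2$. Gluing maps extend to the spaces $D$, so Proposition 3.4 shows that $H_2(X)\to H_2(D)$ is zero. Choosing a compactification of $X$ that contains $D$, we find $W_2H^2(X)=0$.

For the finitely many $d<d_2$, and large $g$, Theorem 2.5(2) identifies $H^2(X)$ with $H^2(\operatorname{Conf}_n\mathbb C^*)$. This embeds in the second cohomology of a hyperplane arrangement complement, and so is pure of weight four.

Now $\mathcal X_g$ is a $\mathbb C^*$-bundle over a finite étale cover of $H$. Its Euler class vanishes rationally, because the product of the branch points is a unit that is nonconstant on the fibres. Hence $H^*(H)$ embeds in $H^*(\mathcal X_g)$, and $W_1H^1(H)=W_2H^2(H)=0$. Part (1) follows from the exact sequence
$$0\to H^1(\overline H)\to H^1(H)\to\bigoplus_\Delta\mathbb Q\,[\Delta]\to H^2(\overline H)\to W_2H^2(H)\to0,$$
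in which $\Delta$ runs over the boundary divisors and the first map has image $W_1H^1(H)$.

Since $H^1(\overline H)=0$, the first Chern class is injective on $\operatorname{Pic}\overline H\otimes\mathbb Q$. Every line bundle on $H$ extends to $\overline H$, so (2) follows from (1).

On the primitive component, $H^1(X)$ is spanned by the classes of $\prod u_i$ and the discriminant. Only the multiples of the class of $\prod_{i\ne j}(u_i-u_j)/\prod u_i^{n-1}$ descend to $H$. So this component of $H$ has one-dimensional $H^1$, and (3) follows from the same sequence. ∎

**Theorem 4.9.** *Let $g\ge g_0$, and let $a$ be any nonempty vector of nonzero integers with sum zero. Then $\operatorname{Pic}DR_g(a)\otimes\mathbb Q$ is spanned by the components of the divisor on which two branch points of $f$ in $\mathbb C^*$ coincide. A smooth projective model of any component of $DR_g(a)$ has no nonzero holomorphic one-forms or two-forms.*

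*Proof.* The complement of that divisor is $H_g(\mu,\nu)$, so the first claim is Theorem 4.8(2). The second follows from Theorem 4.8(1), since the coarse space of $\overline H$ has quotient singularities. ∎

## References

[ACV] D. Abramovich, A. Corti, A. Vistoli, *Twisted bundles and admissible covers*, Comm. Algebra 31 (2003).

[Ch] T. Church, *Homological stability for configuration spaces of manifolds*, Invent. Math. 188 (2012).

[DE] S. Diaz, D. Edidin, *Towards the homology of Hurwitz spaces*, J. Differential Geom. 43 (1996).

[DP] A. Deopurkar, A. Patel, *The Picard rank conjecture for the Hurwitz spaces of degree up to five*, Algebra Number Theory 9 (2015).

[EVW] J. Ellenberg, A. Venkatesh, C. Westerland, *Homological stability for Hurwitz spaces and the Cohen–Lenstra conjecture over function fields*, Ann. of Math. 183 (2016).

[GRW] S. Galatius, O. Randal-Williams, *Homological stability for moduli spaces of high dimensional manifolds. II*, Ann. of Math. 186 (2017).

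[HM] J. Harris, I. Morrison, *Moduli of curves*, Springer, 1998.

[HV] A. Hatcher, K. Vogtmann, *Tethers and homology stability for surfaces*, Algebr. Geom. Topol. 17 (2017).

[HW] A. Hatcher, N. Wahl, *Stabilization for mapping class groups of 3-manifolds*, Duke Math. J. 155 (2010).

[JKK] T. Jarvis, R. Kaufmann, T. Kimura, *Pointed admissible $G$-covers and $G$-equivariant cohomological field theories*, Compos. Math. 141 (2005).

[Ka] N. Katz, appendix to C. Hooley, *On the number of points on a complete intersection over a finite field*, J. Number Theory 38 (1991).

[LL1] A. Landesman, I. Levy, *Homological stability for Hurwitz spaces and applications*, arXiv:2503.03861.

[LL2] A. Landesman, I. Levy, *The stable homology of Hurwitz modules and applications*, arXiv:2510.02068.

[Ma] Z. Y. Ma, *Optimal homological stability: bounding secondary terms of Cohen–Lenstra moments and $S_d$-fields over $\mathbb F_q[t]$*, arXiv:2611.23721.

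[Mu] S. Mullane, *The Hurwitz space Picard rank conjecture for $d>g-1$*, Adv. Math. 430 (2023).

[Pe] D. Petersen, *On the operad structure of admissible $G$-covers*, Algebra Number Theory 7 (2013).

[RWW] O. Randal-Williams, N. Wahl, *Homological stability for automorphism groups*, Adv. Math. 318 (2017).

[Wa] B. Wajnryb, *Orbits of Hurwitz action for coverings of a sphere with two special fibers*, Indag. Math. 7 (1996).

[We] H. Wen, *The rational Picard group of simple Hurwitz spaces*, arXiv:2611.37988.
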